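# Second-order asymptotics for the discrimination of quantum channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study asymmetric hypothesis testing between two finite-dimensional quantum channels under arbitrary adaptive strategies. The null channel is arbitrary, and the alternative has a positive definite Choi matrix. We first prove operator estimates for one channel use that do not depend on the size of the memory. We then determine the term of order $\sqrt n$ in the logarithm of the optimal type II error. Its coefficient is a quantile of a two-piece normal law, whose two parameters are amortized variances. No additivity is assumed.

## 1. Introduction

The quantum Stein lemma [9, 14] identifies the relative entropy as the optimal error exponent for testing one state against another. Li [11] and Tomamichel and Hayashi [16] found the next term. With $n$ copies and type I error at most $\varepsilon$, minus the logarithm of the optimal type II error is
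$$nD+\sqrt{nV}\,\Phi^{-1}(\varepsilon)+O(\log n),$$
where $V$ is the relative entropy variance and $\Phi$ is the standard normal distribution function.

For two channels $\mathcal N,\mathcal M$, the experimenter may entangle the inputs, keep a quantum memory and adapt each input to the earlier outputs. Let $\beta_n(\varepsilon)$ be the optimal type II error after $n$ uses. Its exponent was found by Hayashi [8] for classical channels, by Cooney, Mosonyi and Wilde [3] when $\mathcal M$ is a replacer, and by Wilde, Berta, Hirche and Kaur [20] for classical–quantum channels. For general channels and vanishing $\varepsilon$, Wang and Wilde [18] showed that it is the amortized relative entropy of [20],
$$D_*=\sup_{\rho_{RA},\sigma_{RA}}\big[D(\mathcal N\rho\|\mathcal M\sigma)-D(\rho\|\sigma)\big].\tag{1}$$
Fang, Fawzi, Renner and Sutter [5] proved that $D_*$ is the regularized channel relative entropy, and that the regularization cannot be dropped. The strong converse question at fixed $\varepsilon$ is studied in [6]; see [2] for recent strong converses for regularized capacities. Our subject is the next term in the expansion. We know of no earlier determination of it for channels whose exponent needs regularization.

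Two natural approaches are too coarse. One can repeat a fixed entangled block and apply the theorem for states, but a fixed block may lose a term linear in $n$. The parallelization bounds of [1] are also not accurate to $o(\sqrt n)$. In the other direction, the Rényi chain rule [7] gives, for $\alpha>1$,
$$-\log\beta_n(\varepsilon)\le n\widetilde D^{\rm reg}_\alpha(\mathcal N\|\mathcal M)+\frac{\alpha}{\alpha-1}\log\frac1{1-\varepsilon}.$$
The right side always exceeds $nD_*$, so it has the wrong dependence on $\varepsilon$ even for states.

We work instead with a log-likelihood observable on the purified experiment. It is the relative modular observable behind the Nussbaum–Szkoła distributions [13], with a free positive operator on the environment as in Wilde's optimized divergences [19]. After a small regularization, one channel use changes this observable by an operator of norm $O(\log n)$, whatever the size of the memory. Formula (1) then becomes an operator bound on the drift. Moreover, on every vector where the drift is nearly maximal, the conditional variance lies nearly in an interval $[V_-,V_+]$, defined in (8) below.

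Put $a=\sqrt{V_-}$ and $b=\sqrt{V_+}$. When $\mathcal M$ has a positive definite Choi matrix, we obtain (Theorem 4.4)
$$-\log\beta_n(\varepsilon)=nD_*+r(\varepsilon)\sqrt n+o(\sqrt n),\tag{2}$$
where $r=0$ if $b=0$, and otherwise
$$r(\varepsilon)=\begin{cases}a\,\Phi^{-1}\!\Big(\dfrac{(a+b)\varepsilon}{2a}\Big),&\varepsilon\le\dfrac a{a+b},\\[3mm]-b\,\Phi^{-1}\!\Big(\dfrac{(a+b)(1-\varepsilon)}{2b}\Big),&\varepsilon>\dfrac a{a+b}.\end{cases}\tag{3}$$
If $V_-=V_+$, this is the usual normal approximation, and parallel strategies attain it. In general it is approached by a bounded number of parallel rounds, with only classical information passed between them.

The law behind (3) is known from classical problems. It arises in McNamara's control of a diffusion coefficient [12] and in the "timid/bold" feedback codes of Wagner, Shende and Altuğ [17]. We use their switching rule. Our upper bound is an operator version of Peng's proof of the central limit theorem under variance uncertainty [15]. What we add is the reduction of a quantum experiment with unbounded memory to this scalar control problem, in both directions.

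Section 2 introduces the problem and our tools. Section 3 contains the estimates for one channel use, and Section 4 proves (2). The proofs of the auxiliary statements are in the appendices.

## 2. Preliminaries

### 2.1. Notation

All Hilbert spaces are finite-dimensional, and logarithms are natural. We write $d_X$ for the dimension of $X$ and $\pi_X=1_X/d_X$. Subscripts denote marginals, and identity factors are omitted. Powers and logarithms of a singular state are taken on its support. We set $\mathrm{ad}_HY=[H,Y]$ and write Fourier representations as $h(x)=\int e^{isx}\hat h(s)\,ds$. The letter $\mathsf N$ denotes a standard normal variable.

Constants $C$ may change from line to line. Like all $O(\cdot)$ and $o(\cdot)$ terms, they never depend on the dimensions of the auxiliary systems $E$ and $R$.

We often use $\omega_{XY}\le d_Y\,\omega_X\otimes1_Y$ for $\omega\ge0$, and the operator monotonicity of $\log x$ and of $x^p$, $0\le p\le1$.

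### 2.2. Some results on operators and tests

The first lemma controls the difference of two comparable logarithms.

**Lemma 2.1.** *Let $\ell\ge1$, and let $H,H'$ be Hermitian with $e^{-\ell}e^H\le e^{H'}\le e^\ell e^H$. For $j\le3$, the $j$th derivative of $s\mapsto e^{-isH}e^{isH'}$ is bounded on $\mathbb R$ by $C\ell^j$. For $j\le2$,*
$$\|\mathrm{ad}_H^j(H'-H)\|\le C\ell^{j+1}.$$

The second is a stability statement for data processing. Its proof uses an analytic function of the type found in the theory of recovery maps [10].

**Lemma 2.2.** *Let $\Psi$ be a purification of a state $\rho_{EF}$. Let $\mu>0$ on $EF$ satisfy $\mu\ge e^{-\ell}\mu_E$, where $\ell\ge\max(1,\log d_F)$. Put*
$$J=\log\rho_{EF}-\log\rho_E-\log\mu+\log\mu_E,\qquad\Delta=\langle\Psi,J\Psi\rangle.$$
*Then $\Delta\ge0$ and $\|(\log\rho_{EF}-\log\rho_E)\Psi\|\le C$. If $\Delta\le1$, then*
$$\|J\Psi\|^2\le C(\ell^3\Delta)^{1/2}.$$
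*The constants depend only on $d_F$.*

The third relates log-likelihood observables to measurements. Part (2) is a nested form of Li's construction [11].

**Lemma 2.3.** *Let $\Psi$ be a unit vector on $E\otimes X$ with marginal $\rho_E$. Let $\nu>0$ be a state on $E$, let $\tau>0$ on $X$, and put $L=\log\nu-\log\tau$.*

1. *If $\rho_E\le2\nu$, the $X$-marginal of the vector $e^{-L/2}h(L)\Psi$ is at most $2\|\hat h\|_1^2\,\tau$.*
2. *There are projections $T_j$ on $X$, decreasing in $j\in\mathbb Z$, such that $\|T_j\Psi\|\ge\|1_{\{L\ge j\}}\Psi\|$ and $\operatorname{tr}T_j\tau\le2e^{-j}$.*

These lemmas are proved in Appendices A–C.

We also use a continuous form of the IMS localization formula [4]. If $\chi$ is real, $\int\chi^2=1$ and $H$ is Hermitian, then
$$\int\chi(H-y)\,Y\,\chi(H-y)\,dy=\mathbb E\big[e^{-i\mathsf TH}Ye^{i\mathsf TH}\big],\tag{4}$$
where $\mathsf T$ has the symmetric density $2\pi|\hat\chi|^2$. In an eigenbasis of $H$, this is Plancherel's identity.

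### 2.3. The discrimination problem

Let $\mathcal N,\mathcal M$ be channels from $A$ to $B$. An *adaptive strategy* consists of a state on $R_1A$, channels from $R_tB$ to $R_{t+1}A$ applied between the uses, and a test $0\le T\le1$ on $R_nB$. The memories $R_t$ have arbitrary finite dimensions.

The number $\beta_n(\varepsilon)$ is the infimum of the acceptance probability under $\mathcal M$, over strategies that accept with probability at least $1-\varepsilon$ under $\mathcal N$. We write $\beta_n^\parallel(\varepsilon)$ for the infimum over *parallel* strategies, which prepare all inputs at once. In both classes the attainable pairs of probabilities form a convex subset of the plane. Classical randomization is therefore free.

We make the following assumption throughout.

**(H)** The Choi matrix of $\mathcal M$ is positive definite. Equivalently, there is $c>0$ such that $\mathcal M\sigma\ge c\,\sigma_R\otimes1_B$ for all $R$ and all $\sigma_{RA}\ge0$.

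Fix a Stinespring isometry $U:A\to BF$ of $\mathcal N$, and put $Q=1-UU^*$. Let $\psi$ be a unit vector on $ERA$, and let $\sigma>0$ on $RA$, not necessarily normalized. Write $\Psi=U\psi$, with marginals $\rho_{EF}$ and $\rho_E$. Define
$$g(\psi,\sigma)=\langle\Psi,(\log\rho_{EF}-\log\mathcal M\sigma)\Psi\rangle-\langle\psi,(\log\rho_E-\log\sigma)\psi\rangle,\tag{5}$$
$$v(\psi,\sigma)=\|Q(\log\rho_{EF}-\log\mathcal M\sigma)\Psi\|^2.\tag{6}$$
The gain $g$ is the bracket in (1) for the $RA$-marginal of $\psi$. Hence $D_*=\sup g$.

Every operator $Y$ on $ER$ satisfies
$$QYU=0.\tag{7}$$
So in (6) we may subtract $\log\rho_E-\log\sigma_R$. By (H) and Lemma 2.2, $v$ is uniformly bounded. The same facts, with $\sigma\le d_A\sigma_R$, show that $D_*<\infty$. The *amortized variances* are the monotone limits
$$V_-=\lim_{\delta\downarrow0}\ \inf_{g(\psi,\sigma)\ge D_*-\delta}v(\psi,\sigma),\qquad V_+=\lim_{\delta\downarrow0}\ \sup_{g(\psi,\sigma)\ge D_*-\delta}v(\psi,\sigma).\tag{8}$$
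Like $D_*$, they involve one channel use and auxiliary systems of arbitrary size. We put $G(x)=\max(V_-x,V_+x)$.

## 3. Estimates for one channel use

### 3.1. The drift and variance operators

Let $0<\eta\le1/3$ and $\ell=\log(1/\eta)$. We call positive definite operators $\mu_{EF},\sigma_{RA}$ an *$\eta$-regular pair* if
$$\mu\ge\eta\,\mu_E\otimes\pi_F,\qquad\sigma\ge\eta\,\sigma_R\otimes\pi_A.$$
Such pairs are produced by
$$\mu^\eta=(1-\eta)\mu+\eta\,\mu_E\otimes\pi_F,\qquad\sigma^\eta=(1-\eta)\sigma+\eta\,\sigma_R\otimes\pi_A.$$
These operations preserve $\mu_E$ and $\sigma_R$. By (H),
$$\mu^\eta\ge(1-\eta)\mu,\qquad\sigma^\eta\ge(1-\eta)\sigma,\qquad(1-\eta)\mathcal M\sigma\le\mathcal M\sigma^\eta\le(1+\eta/c)\mathcal M\sigma.\tag{9}$$

For a regular pair, set
$$K=\log\mu_E-\log\sigma_R,\qquad K_0=\log\mu_E-\log\sigma,\qquad K_1=\log\mu-\log\mathcal M\sigma-D_*,$$
and $X_i=K_i-K$. Here $K_0$ acts before the channel and $K_1$ after it. The operator $K$ acts on $ER$, so it commutes with $U$. Define two operators on $ERA$:
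$$S=K_0-U^*K_1U=X_0-U^*X_1U,\qquad\Gamma=U^*K_1QK_1U=U^*X_1QX_1U.$$
They represent the deficit of the drift and the conditional variance.

**Proposition 3.1.** *Let $(\mu,\sigma)$ be $\eta$-regular.*

1. *For $H\in\{\log\mu_E,\log\sigma_R,K,K_0\}$ and $0\le j\le2$,*
$$\|\mathrm{ad}_H^jS\|\le C\ell^{j+1},\qquad\|\mathrm{ad}_H^j\Gamma\|\le C\ell^{j+2}.$$
2. *Every unit vector $\psi$ satisfies*
$$\langle\psi,S\psi\rangle=D_*-g(\psi,\sigma)+\Delta,\tag{10}$$
*where $\Delta\ge0$ is the quantity of Lemma 2.2 for $\Psi=U\psi$. In particular, $S\ge0$.*
3. *If $\langle\psi,S\psi\rangle\le1$, then*
$$\big|\langle\psi,\Gamma\psi\rangle^{1/2}-v(\psi,\sigma)^{1/2}\big|\le C\big(\ell^3\langle\psi,S\psi\rangle\big)^{1/4}.\tag{11}$$

*Proof.* The operator $\mu$ is comparable to $\mu_E$ within a factor $e^{C\ell}$. Likewise, $\sigma$ and $\mathcal M\sigma$ are comparable to $\sigma_R$. Lemma 2.1 therefore applies to these three pairs of logarithms, and also to $(K,K_i)$.

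The first three choices of $H$ commute with $U$ and $Q$, so Leibniz's rule proves (1) for them. For the last choice, use $\mathrm{ad}_{K_0}=\mathrm{ad}_K+\mathrm{ad}_{X_0}$.

Identity (10) follows from the definitions. By (7), the left side of (11) is at most $\|QJ\Psi\|$. Now apply Lemma 2.2, using $\Delta\le\langle\psi,S\psi\rangle$. ∎

**Corollary 3.2.** *Let $\eta=1/n$ and $\lambda=\log^7n$. As $n\to\infty$, uniformly over $\eta$-regular pairs,*
$$V_--o(1)-\lambda S\ \le\ \Gamma\ \le\ V_++o(1)+\lambda S.$$

*Proof.* Take a unit vector $\psi$. If $\langle\psi,S\psi\rangle\le\log^{-4}n$, use (10), (11) and (8). Otherwise $\lambda\langle\psi,S\psi\rangle\ge\log^3n$, whereas $\|\Gamma\|\le C\log^2n$. ∎

### 3.2. A second-order operator inequality

Let $p_k$ be the centered normal density of variance $k^2$.

**Proposition 3.3.** *Fix $M$. Let $f$ be smooth and nondecreasing, with $\|f^{(j)}\|_{L^1}\le M$ for $1\le j\le5$. Put $\varphi(x)=f(x/\sqrt n)$ and $k=n^{1/3}$. Then, uniformly over $f$ and over $1/n$-regular pairs,*
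$$U^*(\varphi*p_k)(K_1)U\le\big[(\varphi+\tfrac12G(\varphi''))*p_k\big](K_0)+o(1/n).$$

*Proof.* Put $\gamma_y=\sqrt{p_k}(K-y)$. We first show that, for $X\in\{X_0,X_1\}$,
$$(\varphi*p_k)(K+X)=\int\gamma_y\big[\varphi(y)+\varphi'(y)X+\tfrac12\varphi''(y)X^2\big]\gamma_y\,dy+O(\ell^4n^{-7/6})\tag{12}$$
in operator norm.

Let $u(s)=e^{-isK}e^{is(K+X)}$. Lemma 2.1 and Taylor's formula give
$$e^{-isK/2}e^{is(K+X)}e^{-isK/2}=u(s/2)u(-s/2)^*=1+isX-\tfrac12s^2X^2+O(|s|^3\ell^3).$$
Next, the identity
$$\sqrt{p_k(x-y)p_k(x'-y)}=p_k\big(\tfrac{x+x'}2-y\big)\,e^{-(x-x')^2/(8k^2)}$$
gives
$$\int e^{isy}\gamma_yY\gamma_y\,dy=e^{-k^2s^2/2}\,e^{isK/2}\,\mathbb E[e^{-i\mathsf TK}Ye^{i\mathsf TK}]\,e^{isK/2},\qquad\mathsf T=\frac{\mathsf N}{2k}.$$
The expectation differs from $Y$ by at most $\|\mathrm{ad}_K^2Y\|/(8k^2)$. So with $e^{isx}$ in place of $\varphi(x)$, the error in (12) is at most
$$C\big(|s|^3\ell^3+|s|\ell^3k^{-2}+s^2\ell^4k^{-2}\big).$$
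For constant functions there is no error. Our hypotheses imply $\int|s|^j|\widehat{\varphi'}(s)|\,ds\le Cn^{-(j+1)/2}$ for $j\le2$. Hence (12) follows from
$$\varphi(x)=\varphi(0)+\int\frac{e^{isx}-1}{is}\,\widehat{\varphi'}(s)\,ds.$$

With $P=X_0-S/2$, we have
$$U^*X_1^2U-X_0^2=\Gamma+(X_0-S)^2-X_0^2=\Gamma-SP-PS.$$
Since $\gamma_y$ commutes with $U$, (12) yields
$$U^*(\varphi*p_k)(K_1)U-(\varphi*p_k)(K_0)=\int\gamma_y\big[-\varphi'(y)S+\tfrac12\varphi''(y)(\Gamma-SP-PS)\big]\gamma_y\,dy+o(1/n).$$

Because $S\ge0$,
$$\pm(SP+PS)\le\lambda S+\lambda^{-1}PSP\le\lambda S+o(1).$$
We also have $|\varphi''|\le C/n$. By Corollary 3.2, the bracket in the integral is therefore at most
$$\tfrac12G(\varphi''(y))+\big(\lambda|\varphi''(y)|-\varphi'(y)\big)S+o(1/n).$$
Taylor's formula applied to the inequalities $\varphi'(y\pm\lambda)\ge0$ gives
$$\lambda|\varphi''(y)|-\varphi'(y)\le\tfrac12\lambda^2\|\varphi'''\|_\infty\le C\lambda^2n^{-3/2}.$$
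As $0\le S\le C\ell$, the middle term is bounded above by $o(1/n)$. The integral is thus at most $h(K)+o(1/n)$, where $h=\frac12G(\varphi'')*p_k$. Finally,
$$\|h(K)-h(K_0)\|\le\|X_0\|\int|s||\hat h(s)|\,ds\le C\ell\,\|\varphi''\|_{L^1}k^{-2}=o(1/n).\qquad∎$$

### 3.3. Nearly optimal pairs with a localized spectrum

The pairs in (8) may have arbitrarily spread spectra. For the lower bound we need the spread to be polynomial in the accuracy.

**Proposition 3.4.** *Let $V\in\{V_-,V_+\}$. For all large $m$ there are an $m^{-5}$-regular pair $(\mu,\sigma)$, a unit vector $\psi$ with $E$-marginal $\mu_E$, and a real number $x_m$, such that*
$$\langle\psi,S\psi\rangle=O(1/m),\qquad\langle\psi,\Gamma\psi\rangle\to V,\qquad\|(K_0-x_m)\psi\|\le3m^{10}.$$

*Proof.* Write $V=V_\pm$ and $\eta=m^{-5}$. By (8), choose pairs with $g\ge D_*-m^{-5}$ and $v\to V$. Replace $\sigma$ by $\sigma^\eta$. By (9), this decreases $g$ by at most $C\eta$ and changes $\sqrt v$ by at most $C\eta$. From now on $\sigma$ stays fixed.

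Call a sequence of vectors $\psi$ *$p$-good* if $g(\psi,\sigma)\ge D_*-O(m^{-p})$ and $v(\psi,\sigma)\to V$. We have a $5$-good sequence. Given a $p$-good sequence with $1\le p\le5$, restrict $E$ to the support of $\rho_E$ and take $\mu=\rho_{EF}^\eta$. Then $\Delta\le-\log(1-\eta)$, and Proposition 3.1 gives
$$\langle\psi,S\psi\rangle=O(m^{-p}),\qquad\langle\psi,\Gamma\psi\rangle\to V.\tag{13}$$

Suppose $p\ge3$, and let $H$ be $\log\sigma_R$ or $\log\mu_E$. Put
$$Y=\pm\Gamma-m^{p-1}S,$$
so that $\langle\psi,Y\psi\rangle\to\pm V$. Apply (4) with $\chi$ the normalized indicator of an interval of length $m^{10}$. Both $\|Y\|$ and $\|[H,Y]\|$ are at most $Cm^4\ell^3$. Moreover,
$$\mathbb E\min(1,|\mathsf T|)\le\mathbb E|\mathsf T|^{1/2}\le Cm^{-5}.$$
Hence the left side of (4) is $Y+o(1)$.

It follows that the normalized projection $\psi'$ of $\psi$ onto some spectral interval of $H$ of length $m^{10}$ satisfies $\langle\psi',Y\psi'\rangle\ge\pm V-o(1)$. Therefore
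$$\langle\psi',S\psi'\rangle\le C\ell^2m^{1-p},\qquad\pm\langle\psi',\Gamma\psi'\rangle\ge\pm V-o(1).$$
By (10), (11) and the extremality of $V$ in (8), the sequence $\psi'$ is $(p-2)$-good.

Perform this step first with $H=\log\sigma_R$. Then recompute $\mu$ and perform it with $H=\log\mu_E$. The second projection acts only on $E$, so it preserves the first localization. It also commutes with the current $\rho_E$, so the logarithms of the new nonzero eigenvalues of $\rho_E$ lie in an interval of length $m^{10}$.

Recompute $\mu$ once more. The resulting vector is $1$-good and lies in a spectral interval of $K$ of length $2m^{10}$. We conclude by (13) and $\|K_0-K\|\le C\ell$. ∎

## 4. Expansion of the optimal error

### 4.1. The limiting control problem

Recall that $a=\sqrt{V_-}$ and $b=\sqrt{V_+}$. Let $\mathsf Z$ equal $-b|\mathsf N|$ with probability $b/(a+b)$, and $a|\mathsf N|$ with probability $a/(a+b)$. If $b=0$, put $\mathsf Z=0$. Define
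$$u(t,x)=\mathbb P(\sqrt t\,\mathsf Z\le x).$$
Formula (3) gives
$$u(1,-r)>1-\varepsilon\ \text{ for }r<r(\varepsilon),\qquad u(1,-r)<1-\varepsilon\ \text{ for }r>r(\varepsilon).\tag{14}$$
We include a proof of the following classical facts (compare [12, 17]).

**Lemma 4.1.**

1. *For $V\in\{V_-,V_+\}$, we have $\partial_tu\ge\frac V2\partial_x^2u$ as distributions on $(0,\infty)\times\mathbb R$.*
2. *Let $\zeta>0$. Let $f$ be continuous and nondecreasing, equal to $0$ on $(-\infty,-\zeta]$ and to $1$ on $[0,\infty)$. For an integer $q$, define*
$$f_q=f,\qquad f_{j-1}(x)=\max_{V\in\{V_-,V_+\}}\mathbb Ef_j\big(x+\sqrt{V/q}\,\mathsf N\big).\tag{15}$$
*Then $\liminf_{q\to\infty}f_0(x)\ge u(1,x-\zeta)$.*

*Proof.* Both claims are immediate if $b=0$.

Suppose $a>0$. On $x<0$, the function $u$ is convex and solves the heat equation with variance $b^2$. On $x>0$, it is concave and solves the heat equation with variance $a^2$. For $t\ge\kappa>0$, both $\partial_x^2u$ and $\partial_tu$ are Lipschitz, also across $x=0$. Hence $\partial_tu=\frac12G(\partial_x^2u)$, which proves (1). Taylor's formula gives
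$$\max_V\mathbb Eu\big(t,x+\sqrt{V/q}\,\mathsf N\big)=u(t+1/q,x)+O_\kappa(q^{-3/2}).$$
Since $f(x)\ge u(\kappa,x-\zeta)-u(\kappa,-\zeta)$, induction yields
$$f_0(x)\ge u(1+\kappa,x-\zeta)-u(\kappa,-\zeta)-O_\kappa(q^{-1/2}).$$
Let $q\to\infty$ and then $\kappa\to0$.

Suppose $a=0<b$. Then $u(t,x)=\min\{1,2\Phi(x/(b\sqrt t))\}$. Its second derivative in $x$ has an additional negative point mass at $0$, so (1) still holds. For (2), choose $V_+$ until the walk enters $[0,\infty)$, and $V_-=0$ afterwards. By the reflection principle, the probability of entering tends to $u(1,x)$. ∎

### 4.2. An upper bound for adaptive strategies

**Theorem 4.2.** *Assume* (H). *For every $\varepsilon\in(0,1)$,*
$$\limsup_{n\to\infty}\frac{-\log\beta_n(\varepsilon)-nD_*}{\sqrt n}\le r(\varepsilon).$$

*Proof.* By keeping all purifying systems in the memory, we may assume that the initial state is a unit vector $\psi_1$ and that the intermediate operations are isometries $W_t$. Put $E_t=F_1\cdots F_t$. Under $\mathcal N$, the purified experiment is
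$$\Psi_t=U\psi_t,\qquad\psi_{t+1}=W_t\Psi_t.$$
For a small $\iota>0$, define positive definite operators
$$\sigma_1=\psi_1\psi_1^*+\iota(1-\psi_1\psi_1^*),\qquad\sigma_{t+1}=e^{D_*}W_t(\mathcal M\sigma_t)W_t^*+\iota(1-W_tW_t^*).$$
Put $\tau=e^{D_*}\mathcal M\sigma_n$. As $\iota\to0$, the operator $e^{-nD_*}\tau$ tends to the final state under $\mathcal M$. If the test $T$ has type II error $\beta$, we can thus choose $\iota$ so that
$$\operatorname{tr}T\tau\le e^{nD_*}\beta+e^{-n}.\tag{16}$$

Let $\nu_n=\frac12(\rho_{E_n}+\pi_{E_n})$, where $\rho_{E_n}$ is the marginal of $\Psi_n$. Let $\nu_t$ be the marginal of $\nu_n$ on $E_t$, with $\nu_0=1$. Define
$$L_t^{\rm in}=\log\nu_{t-1}-\log\sigma_t,\qquad L_t^{\rm out}=\log\nu_t-\log\mathcal M\sigma_t-D_*.$$
Then
$$L_1^{\rm in}\psi_1=0,\qquad L_{t+1}^{\rm in}W_t=W_tL_t^{\rm out}.\tag{17}$$
At step $t$, form $K_0,K_1$ from the regular pair $(\nu_t^{1/n},\sigma_t^{1/n})$, where the superscript denotes the regularization of Section 3.1. By (9),
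$$e^{L_t^{\rm out}}\le e^{K_1+C/n},\qquad e^{K_0}\le e^{L_t^{\rm in}+C/n}.\tag{18}$$

Fix $\kappa>0$ and $x_0\in\mathbb R$, and put $u^\kappa(t,x)=\mathbb Eu(t,x+\kappa\mathsf N)$. Let $\mathsf X$ be a standard logistic variable. Define
$$\varphi_t(x)=\mathbb E\,u^\kappa\Big(1+\kappa-\frac tn,\ x_0+\frac{x+\mathsf X}{\sqrt n}\Big),\qquad\phi_t=\varphi_t*p_k,\qquad k=n^{1/3}.$$
Each $\varphi_t(\sqrt n\,\cdot)$ is a mixture of translates of $\Phi(\cdot/\kappa)$. So Proposition 3.3 applies, with $M$ depending only on $\kappa$. The inequalities of Lemma 4.1(1) are preserved by convolution, and $\partial_t^2u^\kappa$ is bounded for $t\ge\kappa$. Hence
$$\varphi_t+\tfrac12G(\varphi_t'')\le\varphi_{t-1}+O_\kappa(n^{-2}).\tag{19}$$

For bounded, continuous, nondecreasing $h$,
$$\mathbb Eh(x+\mathsf X)=h(-\infty)+\int\frac{e^x}{e^x+e^y}\,dh(y).$$
Thus $\phi_t(x)$ is an operator monotone function of $e^x$, and we may apply it to (18). As $\|\phi_t'\|_\infty=O_\kappa(n^{-1/2})$, Proposition 3.3 and (19) give
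$$U^*\phi_t(L_t^{\rm out})U\le\phi_{t-1}(L_t^{\rm in})+o(1/n).$$
The error is uniform in $t$, in $\iota$ and in the strategy.

Let $\mathsf L$ have the spectral distribution of $L_n^{\rm out}/\sqrt n$ in $\Psi_n$. Iterate the last inequality with the help of (17). The logistic and $p_k$ smoothings are negligible at scale $\sqrt n$, so
$$\mathbb E\,u^\kappa(\kappa,x_0+\mathsf L)\le u^\kappa(1+\kappa,x_0)+o(1).$$
Take $x_0=\zeta-r$ with $\zeta>0$. The left side is then at least $u^\kappa(\kappa,\zeta)\,\mathbb P(\mathsf L\ge r)$. Let $n\to\infty$, then $\kappa\to0$, then $\zeta\to0$. Along any sequence of strategies we obtain
$$\limsup_n\mathbb P(\mathsf L\ge r)\le u(1,-r).\tag{20}$$

It remains to return to the test. Let $\theta(x)=e^x/(1+e^x)$. Then
$$1-\theta(x)=\frac{e^{-x/2}}{2\cosh(x/2)},$$
and the Fourier transform of $1/(2\cosh(x/2))$ is positive with integral $1/2$. Apply Lemma 2.3(1) to $L=L_n^{\rm out}=\log\nu_n-\log\tau$. For every $r'$,
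$$\sqrt{1-\varepsilon}\le\|T^{1/2}\Psi_n\|\le\|\theta(L-r'\sqrt n)\Psi_n\|+\big(e^{r'\sqrt n}\operatorname{tr}T\tau\big)^{1/2}.$$

Suppose that, for some $r''>r(\varepsilon)$, admissible strategies achieve $\beta\le e^{-nD_*-r''\sqrt n}$ for infinitely many $n$. Choose $r(\varepsilon)<r<r'<r''$. By (16), the last term tends to zero. The square of the preceding term is at most $\mathbb P(\mathsf L\ge r)+o(1)$. So (20) gives $1-\varepsilon\le u(1,-r)$, contradicting (14). ∎

### 4.3. A central limit theorem for parallel experiments

The pairs in (1) are not available to the experimenter, since their two states are already distinguishable. We remove this obstacle by taking many copies and localizing the total input log-likelihood in a window of width $o(\sqrt m)$.

**Theorem 4.3.** *Assume* (H), *and let $V\in\{V_-,V_+\}$. For all large $m$ there is a randomized parallel experiment with $m$ uses and an outcome $\mathsf Y_m\in[-\infty,\infty)$ such that:*

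1. *under $\mathcal M$, $\mathbb P(\mathsf Y_m\ge x)\le e^{-x}$ for every real $x$;*
2. *under $\mathcal N$, $(\mathsf Y_m-mD_*)/\sqrt m$ stochastically dominates a variable that converges in law to $\sqrt V\,\mathsf N$.*

*Proof.* Take $(\mu,\sigma,\psi)$ from Proposition 3.4. For $i=0,1$, let $L_i$ be the sum of the $m$ copies of $K_i$. Fix a smooth real $\chi$ supported in $[-1,1]$ with $\int\chi^2=1$. Put $k=m^{2/5}$, $\chi_k=k^{-1/2}\chi(\cdot/k)$, and
$$\xi_y=\chi_k(L_0-y)\,\psi^{\otimes m}.$$
The experimenter draws $y$ with density $\|\xi_y\|^2$, prepares $\xi_y/\|\xi_y\|$, and sends $A^m$ through the channels. By Proposition 3.4 and Chebyshev's inequality, $y$ belongs to
$$I=[mx_m-m^{12},\,mx_m+m^{12}]$$
with probability tending to one.

*The limit law.* Given $y$, let $\mathsf L_1$ have the spectral distribution of $L_1$ in $U^{\otimes m}\xi_y/\|\xi_y\|$. We claim that
$$(\mathsf L_1-y)/\sqrt m\ \longrightarrow\ \sqrt V\,\mathsf N\quad\text{in law}.\tag{21}$$
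Fix a real $z$ and put $s=z/\sqrt m$. Set
$$w(s)=e^{-isK_0/2}U^*e^{isK_1}Ue^{-isK_0/2},\qquad\psi_t=e^{itK_0}\psi.$$
On the spectral support of $\xi_y$ we have $|L_0-y|\le k$. Together with (4), this gives
$$\mathbb Ee^{is(\mathsf L_1-y)}=\int\langle\xi_y,w(s)^{\otimes m}\xi_y\rangle\,dy+O(|s|k)=\mathbb E\big[\langle\psi_{\mathsf T},w(s)\psi_{\mathsf T}\rangle^m\big]+o(1).\tag{22}$$
The law of $k\mathsf T$ is fixed, so $|\mathsf T|\le m^{-1/3}$ with probability tending to one.

With $u_i(s)=e^{-isK}e^{isK_i}$, we have
$$w(s)=u_0(s/2)^*\,U^*u_1(s/2)\,u_1(-s/2)^*\,U\,u_0(-s/2).$$
By Lemma 2.1, $\|w'''\|\le C\ell^3$. Computing the first two derivatives at zero, we get
$$w(s)=1-isS-\tfrac12s^2(\Gamma+S^2)+O(|s|^3\ell^3).$$
The function $e(t)=\langle\psi_t,S\psi_t\rangle$ is nonnegative, and $|e''|\le C\ell^3$ by Proposition 3.1. Consequently, for $|t|\le m^{-1/3}$,
$$e(t)\le e(t)+e(-t)\le2e(0)+C\ell^3t^2\le C\ell^3m^{-2/3}.$$
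In the same range,
$$\langle\psi_t,S^2\psi_t\rangle\le C\ell\,e(t)=o(1),\qquad\langle\psi_t,\Gamma\psi_t\rangle=\langle\psi,\Gamma\psi\rangle+O(\ell^3|t|)=V+o(1).$$
Thus $\langle\psi_t,w(s)\psi_t\rangle=1-z^2V/(2m)+o(1/m)$ uniformly there. Since $\|w(s)\|\le1$, (22) proves (21).

*The measurement.* Given $y$, apply Lemma 2.3(2) to $U^{\otimes m}\xi_y/\|\xi_y\|$, with $\nu=\mu^{\otimes m}$ and $\tau=(e^{D_*}\mathcal M\sigma)^{\otimes m}$. The nested projections define a measurement on $R^mB^m$ with an outcome $\mathsf J\in\mathbb Z\cup\{-\infty\}$, where $T_j$ is the event $\mathsf J\ge j$. Put
$$\mathsf Y_m=\mathsf J-y+mD_*-2k\quad\text{if }y\in I,$$
and $\mathsf Y_m=-\infty$ otherwise. Under $\mathcal N$, and given $y$, the outcome $\mathsf J$ stochastically dominates $\lfloor\mathsf L_1\rfloor$. As $k=o(\sqrt m)$, assertion (2) follows from (21).

*The alternative.* Write $\xi_y=e^{-L_0/2}h(L_0)\psi^{\otimes m}$ with $h(x)=e^{x/2}\chi_k(x-y)$. Then
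$$\|\hat h\|_1\le C(\|h\|_2+\|h'\|_2)\le Ce^{(y+k)/2}.$$
Since $\mu_E$ is the marginal of $\psi$, Lemma 2.3(1) bounds the $R^mA^m$-marginal of $\xi_y$ by $Ce^{y+k}\sigma^{\otimes m}$. Its image under $\mathcal M^{\otimes m}$ is therefore at most $Ce^{y+k-mD_*}\tau$. Integrating over $y$, we obtain under $\mathcal M$
$$\mathbb P(\mathsf Y_m\ge x)\le\int_ICe^{y+k-mD_*}\cdot2e^{-(x+y-mD_*+2k)}\,dy\le Cm^{12}e^{-k}e^{-x}.$$
This proves (1) for large $m$. ∎

### 4.4. The second-order term

**Theorem 4.4.** *Let $\mathcal N$ be any channel, and let $\mathcal M$ satisfy* (H). *For every $\varepsilon\in(0,1)$,*
$$-\log\beta_n(\varepsilon)=nD_*+r(\varepsilon)\sqrt n+o(\sqrt n),$$
*where $r(\varepsilon)$ is given by* (3) *and* (8). *Every coefficient smaller than $r(\varepsilon)$ is attained with a number of parallel rounds independent of $n$, and with only classical information passed between rounds.*

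*Proof.* Theorem 4.2 gives the upper bound. For the lower bound, fix $r<r(\varepsilon)$ and $\zeta>0$. By (14) and Lemma 4.1(2), choose $q$ such that $f_0(\zeta-r)>1-\varepsilon$. Put $m=\lfloor n/q\rfloor$.

Run $q$ experiments from Theorem 4.3 in succession, with outcomes $\mathsf Y^{(1)},\dots,\mathsf Y^{(q)}$. Keep the score
$$\mathsf S_j=\zeta-r+\frac1{\sqrt{mq}}\sum_{i\le j}(\mathsf Y^{(i)}-mD_*).$$
In round $j$, use a value of $V$ that attains the maximum in (15) at $x=\mathsf S_{j-1}$. We set $f_j(-\infty)=0$.

The functions $f_j$ are bounded, nondecreasing and uniformly continuous. By Theorem 4.3(2), under $\mathcal N$,
$$\mathbb Ef_j(\mathsf S_j)\ge\mathbb Ef_{j-1}(\mathsf S_{j-1})-o(1).$$
Hence, for large $n$, the event $\mathsf S_q\ge-\zeta$ has probability greater than $1-\varepsilon$. We accept on this event, which reads
$$\sum_{j\le q}\mathsf Y^{(j)}\ge x_n:=mqD_*+(r-2\zeta)\sqrt{mq}.$$

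Under $\mathcal M$, and conditionally on the past, each outcome is stochastically dominated by a standard exponential variable. The sum is thus dominated by a gamma variable of shape $q$. So the type II error is at most $(1+|x_n|)^qe^{-x_n}$, and
$$-\log\beta_n(\varepsilon)\ge nD_*+(r-2\zeta)\sqrt n-O(\log n).$$
Let $r\uparrow r(\varepsilon)$ and $\zeta\downarrow0$. ∎

**Corollary 4.5.** *Under* (H),
$$-\log\beta_n^\parallel(\varepsilon)\ge nD_*+\max_{V\in\{V_-,V_+\}}\sqrt{nV}\,\Phi^{-1}(\varepsilon)+o(\sqrt n).$$
*If $V_-=V_+=V$, then $-\log\beta_n(\varepsilon)$ and $-\log\beta_n^\parallel(\varepsilon)$ both equal*
$$nD_*+\sqrt{nV}\,\Phi^{-1}(\varepsilon)+o(\sqrt n).$$

*Proof.* Threshold the outcome of Theorem 4.3 with $m=n$. The second claim then follows from Theorem 4.2. ∎

In the setting of [3], the amortized variances reduce to ordinary ones. For states, let
$$V(\rho\|\sigma)=\operatorname{tr}\rho(\log\rho-\log\sigma)^2-D(\rho\|\sigma)^2.$$
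The following statement is proved in Appendix D.

**Proposition 4.6.** *Suppose that $\mathcal M$ replaces its input by a state $\omega>0$. Then $D_*$ is the maximum of $D(\mathcal N\phi\|\phi_{A'}\otimes\omega)$ over pure states $\phi$ on $A'A$, with $A'\cong A$. The numbers $V_-$ and $V_+$ are the minimum and the maximum of $V(\mathcal N\phi\|\phi_{A'}\otimes\omega)$ over the maximizers.*

**Remark 4.7.** The case $V_-<V_+$ occurs. Take a classical channel with two inputs whose output laws have the same relative entropy to $\omega$ but different variances. Whenever $V_-<V_+$, the coefficient $r(\varepsilon)$ is strictly larger than both Gaussian coefficients in Corollary 4.5.

**Remark 4.8.** Assumption (H) holds on an open set of channels of full measure. It does not remove the need for regularization, since the nonadditivity found in [5] persists when $\mathcal M$ is mixed with a small amount of completely depolarizing noise. We do not prove (2) for singular Choi matrices, where the comparison of $\mathcal M\sigma$ with $\sigma_R$ can fail. Nor do we determine the optimal parallel coefficient when $V_-<V_+$.

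## Appendix A: Proof of Lemma 2.1

Put $u(z)=e^{-zH}e^{zH'}$ and $X=H'-H$. Operator monotonicity of powers gives $\|u(z)\|\le e^{\ell|\operatorname{Re}z|}$ for $|\operatorname{Re}z|\le1/2$. Cauchy's estimates on discs of radius $1/(2\ell)$ centered on the imaginary axis prove the first claim.

From $u'(z)=e^{-zH}Xe^{zH}u(z)$, we get $u'(0)=X$, $u''(0)=X^2-[H,X]$, and
$$u'''(0)=\mathrm{ad}_H^2X-2[H,X]X-X[H,X]+X^3.$$
These identities give the three remaining bounds in turn. ∎

## Appendix B: Proof of Lemma 2.2

Consider the entire functions
$$\alpha(z)=\rho_E^{-z}\rho_{EF}^z\Psi,\qquad\gamma(z)=\mu_E^{-z}\mu^z\Psi.$$
They are unit vectors on the imaginary axis. We have $\|\alpha(z)\|^2\le d_F$ on $\operatorname{Re}z=1/2$, because $\rho_{EF}\le d_F\rho_E$. The same bound holds on $\operatorname{Re}z=-1/2$, because $\operatorname{tr}(\rho_E\otimes1_F)=d_F$. It therefore holds between these lines. Cauchy's estimate bounds $\alpha'(0)=(\log\rho_{EF}-\log\rho_E)\Psi$. As in Appendix A, $\|\gamma(z)\|\le e^{\ell|\operatorname{Re}z|}$ on the same strip.

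Define
$$f(z)=\langle\alpha(-\bar z),\gamma(z)\rangle=\operatorname{tr}\big[\rho_{EF}^{1-z}\rho_E^z\mu_E^{-z}\mu^z\big].$$
On $\operatorname{Re}z=0$ we have $|f|\le1$. On $\operatorname{Re}z=1/2$, both $\rho_{EF}^{1-z}$ and $\rho_E^z\mu_E^{-z}\mu^z$ have Hilbert–Schmidt norm one. By the three-lines theorem, $|f|\le1$ for $0\le\operatorname{Re}z\le1/2$. Since $f(0)=1$ and $f'(0)=-\Delta$, we get $\Delta\ge0$.

Expanding the identity $2-2\operatorname{Re}f(is)=\|\alpha(is)-\gamma(is)\|^2$ at $s=0$ gives
$$\operatorname{Re}f''(0)=\|J\Psi\|^2.$$
Also $|f|\le C$ for $|z|\le1/(2\ell)$. So for $0<x\le1/(4\ell)$,
$$1\ge\operatorname{Re}f(x)\ge1-\Delta x+\tfrac12x^2\|J\Psi\|^2-C\ell^3x^3.$$
Take $x=\frac14\sqrt{\Delta/\ell^3}$ if $\Delta>0$, and let $x\to0$ if $\Delta=0$. ∎

## Appendix C: Proof of Lemma 2.3

(1) The $E$-marginal of $\nu^{-1/2+is}\Psi$ is at most $2\cdot1_E$. The two marginals of a vector have the same nonzero spectrum, so its $X$-marginal is at most $2\cdot1_X$. For every $T\ge0$ on $X$, it follows that
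$$\|T^{1/2}e^{-L/2+isL}\Psi\|^2\le2\operatorname{tr}T\tau.$$
Integrate against $\hat h$ and use the triangle inequality.

(2) Write $\Psi=\sum_ie_i\otimes x_i$, where $(e_i)$ is an orthonormal eigenbasis of $\nu$ with eigenvalues $\nu_i$. Put
$$x_{ij}=1_{\{\tau\le e^{-j}\nu_i\}}x_i.$$
Let $T_j$ project onto the span of all $x_{ij'}$ with $j'\ge j$. The vector $1_{\{L\ge j\}}\Psi=\sum_ie_i\otimes x_{ij}$ lies in the range of $1\otimes T_j$, which gives the first inequality.

For the second, apply the Gram–Schmidt process to the spanning vectors in increasing order of $e^{-j'}\nu_i$. The vector produced from $x_{ij'}$, if there is one, lies in the spectral subspace $\{\tau\le e^{-j'}\nu_i\}$. Hence
$$\operatorname{tr}T_j\tau\le\sum_{j'\ge j}\sum_ie^{-j'}\nu_i\le2e^{-j}.\qquad∎$$

## Appendix D: Proof of Proposition 4.6

In this appendix $H$ denotes the von Neumann entropy. For a state $\rho_A$ with purification $\phi$, put
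$$j(\rho_A)=H(A)-H(F)-\operatorname{tr}\rho_B\log\omega,\qquad w(\rho_A)=\|Q(\log\rho_F-\log\omega)U\phi\|^2.$$
Both functions are continuous, and $j(\rho_A)=D(\mathcal N\phi\|\phi_{A'}\otimes\omega)$.

For any $(\psi,\sigma)$, data processing gives
$$\langle\psi,(\log\sigma-\log\sigma_R)\psi\rangle\le H(R)-H(RA)=H(AE)-H(E).$$
Therefore
$$g(\psi,\sigma)\le j(\rho_A)-I(B;E|F).\tag{23}$$
Conversely, take $E$ trivial, $\psi=\phi$ and $\sigma=\phi\phi^*+\iota1$. Then $v=w(\rho_A)$, and $g\to j(\rho_A)$ as $\iota\to0$. Hence $D_*=\max j$, and $[V_-,V_+]$ contains the value of $w$ at each maximizer.

Now suppose $g\ge D_*-\delta$. By (23), $j(\rho_A)\ge D_*-\delta$ and $I(B;E|F)\le\delta$. Put $\vartheta=(1-\delta)\rho_{BF}+\delta\pi_{BF}$. Apply Lemma 2.2 with $(EF,B)$ in place of $(E,F)$ and with $\mu=1_E\otimes\vartheta$. Here $\Delta\le\delta-\log(1-\delta)$ and $\ell=O(\log(1/\delta))$. So, as $\delta\to0$,
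$$\|(\log\rho_{BEF}-\log\rho_{EF}-\log\vartheta+\log\vartheta_F)\Psi\|\to0.$$
The operators $\rho_{BEF}$ and $\vartheta$ commute with $Q$, so $Q$ annihilates their two terms. Also $\|(\log\vartheta_F-\log\rho_F)\Psi\|\to0$ uniformly, since $\vartheta_F=(1-\delta)\rho_F+\delta\pi_F$. Thus $v(\psi,\sigma)-w(\rho_A)\to0$. By compactness, $V_-$ and $V_+$ are the extreme values of $w$ on the maximizers of $j$.

Finally, the entropy of a marginal is a $C^1$ function of the vector $\phi$. At a maximizer, the Lagrange condition on the unit sphere reads
$$U^*(\log\rho_F-\log\omega-\log\phi_{A'}-D_*)U\phi=0.$$
So the vector $(\log\rho_F-\log\omega-\log\phi_{A'}-D_*)U\phi$ lies in the range of $Q$. Its squared norm is $V(\mathcal N\phi\|\phi_{A'}\otimes\omega)$, and by (7) it is also $w(\rho_A)$. ∎
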